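\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\renewcommand{\SS}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sca}[2]{\langle #1\,|\,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\AdS}{AdS}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Density of quasi-Fuchsian AdS limit sets]
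{Limit sets of quasi-Fuchsian AdS representations are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a uniform arithmetic lattice of simplest type in $\SO_0(1,n)$, $n\geq2$. We prove that every achronal $(n-1)$-sphere of $\Ein_n$ which is not purely lightlike is approximated by limit sets of quasi-Fuchsian representations, into $\SO_0(2,n)$, of finite index subgroups of $\Gamma$. Thus, in every dimension, the anti-de Sitter Teichm\"uller spaces of the finite covers of a single closed hyperbolic manifold are dense in the space of all globally hyperbolic regular domains. The same holds in every pseudo-hyperbolic space $\HH^{n,q}$.

The representations take their values in a fixed arithmetic group. It follows that Anosov subgroups isomorphic to closed hyperbolic $n$-manifold groups are ubiquitous in uniform orthogonal lattices. The representations also become deformations of Fuchsian ones as soon as one time dimension is added.

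The proof folds $\HH^n$ by time reflections, along creases that are allowed to cross, and shows that any finite sequence of such folds closes up in a finite cover.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\geq2$, and let $\Gamma$ be a torsion-free uniform lattice of $\SO_0(1,n)$. A representation $\rho:\Gamma\to\SO_0(2,n)$ is \emph{quasi-Fuchsian} when it is faithful and discrete and leaves invariant an acausal $(n-1)$-sphere, its \emph{limit set}, in the conformal boundary $\Ein_n$ of the anti-de Sitter space $\AdS_{n+1}$. Such representations are Anosov, and they are holonomies of globally hyperbolic spatially compact (GHC) spacetimes \cite{BM}. Barbot proved that they fill entire connected components of the representation variety \cite{Bar}. Every closed hyperbolic manifold therefore has an anti-de Sitter Teichm\"uller space. This paper is about how much these spaces contain.

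They can all be compared inside one space, whose definition involves no group. Let $\cS_n$ be the set of achronal $(n-1)$-spheres of $\Ein_n$ that are not purely lightlike, with the Hausdorff topology. Its elements are graphs of $1$-Lipschitz maps $\SS^{n-1}\to\SS^1$, so it is infinite dimensional for every $n$. Each $\Lambda\in\cS_n$ determines a globally hyperbolic domain $E(\Lambda)\subset\AdS_{n+1}$, and the GHC spacetimes are the quotients of these domains that happen to be spatially compact. Our main result is that spatial compactness cannot be detected at any finite scale, even when the topology is prescribed up to finite covers.

\begin{theo}\label{thm:main}
Let $\Gamma$ be a uniform arithmetic lattice of simplest type in $\SO_0(1,n)$, $n\geq2$. The limit sets of the quasi-Fuchsian representations into $\SO_0(2,n)$ of the torsion-free finite index subgroups of $\Gamma$ are dense in $\cS_n$.
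\end{theo}

A lattice is \emph{of simplest type} if it is commensurable, up to conjugacy, with the group of units of a quadratic form over a totally real number field. Uniform examples exist in all dimensions, and for even $n$ every arithmetic lattice is of this type.

For $n=2$ such a statement is expected. By the work of Mess \cite{Mes}, quasi-Fuchsian representations are then pairs of hyperbolic structures on a surface, and their limit sets are the graphs of the associated circle homeomorphisms. For $n\geq3$ the picture has been very different. The hyperbolic structure is rigid, and the basic way to deform it in $\SO_0(2,n)$ is to bend along \emph{disjoint} totally geodesic hypersurfaces. Bendings along hypersurfaces that cross cannot be combined in general, as Johnson and Millson observed \cite{JM}. Monclair, Schlenker and Tholozan \cite{MST} combined them when all the hypersurfaces pass through a common locus of codimension two. Further examples, for groups that are not lattices, come from Coxeter groups \cite{LM} and from Gromov--Thurston manifolds \cite{MST}. Each of these constructions has a very particular shape. Theorem~\ref{thm:main} shows that no such restriction is forced by the geometry.

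Beyrer and Kassel \cite{BK} extended Barbot's theorem to the pseudo-hyperbolic spaces $\HH^{n,q}$, of which $\AdS_{n+1}$ is the case $q=1$. Together with Benoist's spaces of convex projective structures, the resulting components are the main examples of the higher dimensional higher Teichm\"uller spaces sought in \cite[\S14]{Wie}. Our result holds for all of these signatures. We denote by $\cS_{n,q}$ the space of achronal $(n-1)$-spheres of $\partial\HH^{n,q}$ containing no pair of opposite points, so that $\cS_{n,1}=\cS_n$. Definitions are recalled in Section~\ref{sec:prelim}.

\begin{theo}\label{thm:general}
Let $n\geq2$, $q\geq1$, and let $\Gamma$ be a uniform arithmetic lattice of simplest type in $\SO_0(1,n)$. There is an arithmetic lattice $\Delta\subset\OO(q+1,n)$ with the following property. For every $\Lambda\in\cS_{n,q}$ and every $\varepsilon>0$, there are a torsion-free finite index subgroup $\Gamma'\subset\Gamma$ and a quasi-Fuchsian, $\HH^{n,q}$-convex cocompact representation $\rho:\Gamma'\to\SO_0(q+1,n)$ such that:
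\begin{enumerate}
\item the limit set of $\rho$ is at distance at most $\varepsilon$ from $\Lambda$;
\item $\rho(\Gamma')$ is contained in $\Delta$;
\item $\rho\oplus1$ lies in the connected component of the Fuchsian representation in $\Hom(\Gamma',\SO_0(q+2,n))$.
\end{enumerate}
\end{theo}

By items (1) and (3), every achronal sphere of $\cS_n$ is approximated by limit sets of deformations of Fuchsian representations into $\SO_0(3,n)$. In terms of spacetimes and of their maximal slices, item (1) reads as follows.

\begin{cor}\label{cor:limits}
Let $\Gamma$ be as above.
\begin{enumerate}
\item For every $\Lambda\in\cS_n$, every compact subset of $E(\Lambda)$ embeds isometrically in a GHC anti-de Sitter spacetime whose fundamental group is a finite index subgroup of $\Gamma$.
\item Every complete maximal spacelike $n$-submanifold of $\HH^{n,q}$ is a limit, smoothly on compact sets, of complete maximal submanifolds on which finite index subgroups of $\Gamma$ act properly and cocompactly by ambient isometries.
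\end{enumerate}
\end{cor}

In particular, a closed local condition that holds on the maximal slices of all these compact quotients, such as a curvature bound, holds on all complete maximal submanifolds.

Item (2) of Theorem~\ref{thm:general} has a consequence for lattices of higher rank. Kahn and Markovic \cite{KM} found nearly Fuchsian surface groups everywhere in closed hyperbolic $3$-manifolds. Cooper and Futer \cite{CF} proved ubiquity of quasi-Fuchsian surfaces in the cusped case, and Kahn, Labourie and Mozes \cite{KLM} found Anosov surface groups in many uniform lattices. Manifold groups of higher dimension have been placed in arithmetic groups by bending \cite{BL}, and by cutting and pasting totally geodesic hypersurfaces \cite{HJ}. We obtain such subgroups with essentially arbitrary limit sets.

\begin{theo}\label{thm:ubiquity}
Let $n\geq2$, $q\geq1$, and let $\Delta$ be a uniform lattice of $\SO_0(q+1,n)$ which is commensurable, up to conjugacy, with the group of units of a quadratic form. (If $n+q$ is even, every uniform lattice is of this kind.) There is a closed hyperbolic $n$-manifold $M$ such that every $\Lambda\in\cS_{n,q}$ is a limit of limit sets of Anosov subgroups of $\Delta$ isomorphic to fundamental groups of finite covers of $M$. If $q=1$ and $\Lambda$ spans $\RR^{2,n}$, these subgroups can be taken Zariski dense.
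\end{theo}

Let us describe the proof. A unit timelike vector $e$ defines a reflection $r_e$, and also a \emph{fold}: the map that applies $r_e$ on one side of $e^\perp$ and does nothing on the other. A fold keeps a spacelike submanifold spacelike and does not change its intrinsic metric. We first show that finitely many folds, by vectors close to points of $\Lambda$, push the boundary of a totally geodesic $\HH^n$ as close to $\Lambda$ as we like (Section~\ref{sec:fold}).

We then make the folded map equivariant, without changing it on a large ball (Section~\ref{sec:closing}). The creases cross in a complicated pattern, but this causes no obstruction. A later crease is refracted when it crosses an earlier one, and the holonomy around the crossing is
\[
r_v\;r_{r_vv'}\;r_v\;r_{v'}=1 .
\]
The real issue is to close up the refracted creases in a compact manifold. We replace each vector occurring in the finite model by a whole congruence class of integral vectors. If the congruence is deep enough, nearby vectors have exactly the same scalar products as in the model, so refraction produces only finitely many classes. Finally, the theorems of Barbot and of Beyrer and Kassel show that the resulting representation is Anosov.

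Several ingredients have classical ancestors. Building piecewise isometries by successive folds is the idea of Brehm's extension theorem in Euclidean space \cite{Bre}. Using bounded Galois conjugates to control how hypersurfaces meet in congruence covers goes back to Millson \cite{Mil}. Bending along one hypersurface is due to Johnson and Millson \cite{JM}, and the remark that a bending by a rotation of angle $\pi$ is a fold appears in the introduction of \cite{BK}.

We end with what is not proved here. For $n\geq3$ we do not know whether the representations of Theorem~\ref{thm:general} can be taken to be deformations of Fuchsian representations inside $\SO_0(q+1,n)$ itself. For $q=1$ this is tied to the question of connectedness raised at the end of the introduction of \cite{Bar}, which we do not address. The method also needs many closed totally geodesic hypersurfaces, and it says nothing about lattices that are not arithmetic of simplest type.

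\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq2$ and $q\geq1$.

\subsection{Pseudo-hyperbolic space and its conformal model}
Let $V=\RR^n\oplus\RR^{q+1}$, with the scalar product
\[
\sca{z}{z'}=z_+\cdot z'_+-z_-\cdot z'_-
\]
and orthogonal group $\OO(V)=\OO(q+1,n)$. We put $\HH^{n,q}=\{z:\sca zz=-1\}$. Write $V=V_0\oplus V_1$, where $V_0$ is spanned by $\RR^n$ and the first axis of $\RR^{q+1}$, and $V_1=V_0^\perp$ is negative definite. The upper sheet of $\HH^{n,q}\cap V_0$ is the hyperbolic space $\HH^n$, on which $\sca xy=-\cosh d(x,y)$. We fix a point $o\in\HH^n$.

The projection $\pi:\HH^{n,q}\to\HH^n$ given by $\pi(z)=(z_+,|z_-|)$ satisfies, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:proj}
\cosh d(\pi(z),\pi(z'))\geq-\sca z{z'} .
\end{equation}
Let $\DD^n\subset\SS^n$ be the open upper hemisphere. The map
\[
z\longmapsto(\hat z,\beta)=\left(\frac{(z_+,1)}{|z_-|},\frac{z_-}{|z_-|}\right)
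\]
identifies $\HH^{n,q}$ with $\DD^n\times\SS^q$. The point $\hat z$ depends only on $\pi(z)$, and this identifies $\HH^n$ with $\DD^n$. We have $\sca z{z'}+1=|z_-||z'_-|(\hat z\cdot\hat z'-\beta\cdot\beta')$. Hence, for the spherical distances,
\begin{equation}\label{eq:conf}
\sca z{z'}<-1\iff d(\beta,\beta')<d(\hat z,\hat z').
\end{equation}
The boundary $\partial\HH^{n,q}=\SS^{n-1}\times\SS^q$ is the set of isotropic rays of $V$. For $q=1$ it is the Einstein universe $\Ein_n$.

A \emph{spacelike graph} is the graph $X\subset\HH^{n,q}$ of a map $\DD^n\to\SS^q$ which strictly decreases distances. This map extends to a $1$-Lipschitz map on $\overline{\DD}{}^n$. We denote by $\partial X$ the graph of the extension over $\SS^{n-1}$.

\subsection{Achronal spheres}
An \emph{achronal sphere} is the graph $\Lambda\subset\partial\HH^{n,q}$ of a $1$-Lipschitz map $f:\SS^{n-1}\to\SS^q$. Equivalently, it is a topological $(n-1)$-sphere on which all scalar products are nonpositive. It is \emph{acausal} if $f$ strictly decreases distances, that is, if distinct points of $\Lambda$ have negative scalar product. The space $\cS_{n,q}$ consists of the achronal spheres that contain no pair of opposite points; for $q=1$ these are the ones that are not purely lightlike. We use the uniform distance between the maps $f$, which induces the Hausdorff topology.

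The next lemma is well known.

\begin{lemma}\label{le:acausal}
Acausal spheres are dense in $\cS_{n,q}$.
\end{lemma}

\begin{proof}
Let the graph of $f$ belong to $\cS_{n,q}$. Suppose that $\sum t_if(\omega_i)=0$ with all $t_i>0$. For every $\omega\in\SS^{n-1}$,
\[
0=\sum t_i\,f(\omega_i)\cdot f(\omega)\geq\Big(\sum t_i\omega_i\Big)\cdot\omega .
\]
So $\sum t_i\omega_i=0$, and $f(\omega_i)\cdot f(\omega)=\omega_i\cdot\omega$ for all $i$ and $\omega$. Taking $\omega=-\omega_1$ gives $f(-\omega_1)=-f(\omega_1)$, which is excluded.

Thus $0$ is not in the convex hull of the image of $f$, and this image lies in an open hemisphere. It remains to compose $f$ with the radial contraction of ratio $\lambda<1$ towards the center of that hemisphere, and to let $\lambda$ tend to $1$.
\end{proof}

\subsection{Quasi-Fuchsian representations}
Let $\Gamma$ be a torsion-free uniform lattice of $\SO_0(V_0)=\SO_0(1,n)$. The inclusion $\Gamma\subset\SO_0(V)$ is the \emph{Fuchsian} representation. For any $q$, we call $\rho:\Gamma\to\SO_0(V)$ \emph{quasi-Fuchsian} if it is faithful, discrete and preserves an acausal sphere. We will use the following theorem. For the notion of $\HH^{n,q}$-convex cocompactness, and the fact that it implies the Anosov property, see \cite{DGK} and \cite[\S\S1.2--1.3]{BK}.

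\begin{theo}[{\cite[Theorem 1.4]{Bar} for $q=1$; \cite[\S1.4]{BK}}]\label{thm:BBK}
Let $\Gamma$ be a torsion-free Gromov hyperbolic group and $\rho:\Gamma\to\OO(V)$ a faithful and discrete representation. Assume that $\rho(\Gamma)$ acts properly discontinuously and cocompactly on a spacelike graph $X$. Then $\rho$ is $\HH^{n,q}$-convex cocompact, and no two distinct points of the image of $\partial X$ in $\PP(V)$ are orthogonal.
\end{theo}

\begin{remark}\label{rk:limitset}
In this situation $\partial X$ is acausal. Indeed, if it contained opposite points $\pm u$, all its other points would be orthogonal to $u$. So it embeds in $\PP(V)$, and its distinct points have negative scalar product.

When $\Gamma$ is a uniform lattice of $\SO_0(1,n)$, the image of $\partial X$ in $\PP(V)$ is also the limit set in the sense of Anosov representations. To see this, note that an isotropic vector $(\omega,\beta)$ orthogonal to $\partial X$ would force $\pm(\omega,\beta)\in\partial X$. So the image of $\partial X$ is not contained in the repelling hyperplane of any proximal element, and it contains all attracting fixed points. It therefore contains the Anosov limit set. Both are $(n-1)$-spheres, hence they are equal.
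\end{remark}

\subsection{Arithmetic groups and roots}\label{sub:arith}
Let $K\subset\RR$ be a totally real number field with ring of integers $\cO$. Put $d=n+q+1$, and consider a form $Q=\sum_{i=1}^da_ix_i^2$ with coefficients in $\cO$ such that:
\begin{itemize}
\item $a_1,\dots,a_n$ are positive, $a_{n+1},\dots,a_d$ are negative, and $a_d=-1$;
\item $\sigma(a_i)<0$ for every $i$ and every embedding $\sigma:K\to\RR$ other than the inclusion;
\item the form $\sum_{i=1}^{n+1}a_ix_i^2$ does not represent $0$ nontrivially over $K$.
\end{itemize}
After rescaling the coordinate axes, we identify $(\RR^d,Q)$ with $V$. Then $V_0$ is spanned by the first $n+1$ axes. The module $L=\cO^d$ is the sum of its intersections with $V_0$ and $V_1$, and $\sca LL\subset\cO$. Let
\[
\Delta_Q=\{g\in\OO(V):gL=L\},\qquad\Gamma_Q=\Delta_Q\cap\SO_0(V_0),
\]
where $\SO_0(V_0)$ acts trivially on $V_1$. Then $\Delta_Q$ is a lattice of $\OO(V)$, and $\Gamma_Q$ is a uniform lattice of $\SO_0(V_0)$. We refer to \cite{WM} for these and the other standard facts on arithmetic groups used below.

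Every uniform arithmetic lattice of simplest type in $\SO_0(1,n)$ is commensurable, up to conjugacy, with some $\Gamma_Q$. Indeed, diagonalize its quadratic form and scale it so that the negative coefficient is $-1$. Multiply the other coefficients by squares to make them integral, and add $q$ coefficients equal to $-1$.

\begin{defi}
A \emph{root} is a vector $v\in L$ with $\sca vv=-1$.
\end{defi}

For a root $v$, the reflection
\[
r_v(z)=z+2\sca zv\,v
\]
belongs to $\Delta_Q$. The set of roots is invariant under $\Delta_Q$.

\begin{lemma}\label{le:roots}
Every isotropic ray of $V$ is a limit of rays spanned by roots.
\end{lemma}

\begin{proof}
The nontrivial Galois conjugates of a root lie on the unit spheres of definite forms. So the roots form a closed discrete subset of $\HH^{n,q}$. This subset contains the last basis vector, and it is infinite by Borel's density theorem. Its accumulation set in $\PP(V)$ is therefore a nonempty, closed, $\Delta_Q$-invariant set of isotropic lines.

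The space of isotropic lines is the quotient of $\SO_0(V)$ by a parabolic subgroup, and a lattice acts minimally on such a quotient \cite[Lemma 8.5]{Mos}. So the roots accumulate on every isotropic line. They accumulate on both of its rays, because $-v$ is a root whenever $v$ is.
\end{proof}

\section{Folding hyperbolic space}\label{sec:fold}

\subsection{Locally expanding maps}

\begin{defi}
A continuous map $F:\HH^n\to\HH^{n,q}$ is \emph{locally expanding} if every point has a neighborhood $U$ such that $\sca{F(x)}{F(y)}\leq\sca xy$ for all $x,y\in U$.
\end{defi}

\begin{prop}\label{pro:graph}
Let $F$ be locally expanding. Then $\pi\circ F$ is a homeomorphism of $\HH^n$ with $1$-Lipschitz inverse, and $F$ is a homeomorphism onto a spacelike graph.
\end{prop}

\begin{proof}
Put $\psi=\pi\circ F$. By \eqref{eq:proj}, we have $d(\psi(x),\psi(y))\geq d(x,y)$ locally. So $\psi$ is locally injective, hence a local homeomorphism by invariance of domain. Pull back by $\psi$ the smooth structure and the Riemannian metric of $\HH^n$. The resulting distance $d'$ induces the original topology and satisfies $d'\geq d$, so it is complete. A local isometry defined on a complete connected Riemannian manifold is a covering map. Therefore $\psi$ is a homeomorphism, and $d(\psi(x),\psi(y))=d'(x,y)\geq d(x,y)$ for all $x,y$.

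It follows that $F$ is a homeomorphism onto the graph of a continuous map $h:\DD^n\to\SS^q$. By \eqref{eq:conf}, $h$ strictly decreases distances locally. Since $\DD^n$ is geodesically convex, it does so globally.
\end{proof}

\subsection{Folds}
For $e\in V$ with $\sca ee=-1$, the \emph{fold} $\Phi_e:\HH^{n,q}\to\HH^{n,q}$ is defined by
\[
\Phi_e(z)=z+2\max\big(\sca ze,0\big)\,e .
\]
It is the reflection $r_e$ where $\sca ze\geq0$, and the identity where $\sca ze\leq0$.

\begin{lemma}\label{le:fold}
For all $z,z'\in\HH^{n,q}$:
\begin{enumerate}
\item $\sca{\Phi_e(z)}{\Phi_e(z')}\leq\sca z{z'}$;
\item $\sca{\Phi_e(z)}e\leq0$;
\item if $\sca e{e'}\leq0$, then $\sca{\Phi_e(z)}{e'}\leq\sca z{e'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $z$ and $z'$ lie on the same side of $e^\perp$, item (1) is an equality. If $\sca ze>0>\sca{z'}e$, its left side is $\sca z{z'}+2\sca ze\sca{z'}e$, which is less than $\sca z{z'}$. Items (2) and (3) are immediate from the formula.
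\end{proof}

In particular, composing a locally expanding map with a fold gives a locally expanding map.

\subsection{Approximation by finitely many folds}
Fix a form $Q$ as in Section~\ref{sub:arith}. To a sequence of roots $e_1,\dots,e_m$ we associate the finite subsets $\cG_j\subset\Delta_Q$ and the maps $F_j^0:\HH^n\to\HH^{n,q}$ given by
\[
\cG_0=\{1\},\qquad\cG_j=\cG_{j-1}\cup r_{e_j}\cG_{j-1},\qquad
F^0_j=\Phi_{e_j}\circ\dots\circ\Phi_{e_1}|_{\HH^n}.
\]
The map $F^0_0$ is the inclusion. Each $F_j^0$ is locally expanding, so its image is a spacelike graph. We call the sequence \emph{generic} if $e_j\notin gV_1$ for every $j$ and every $g\in\cG_{j-1}$.

\begin{prop}\label{pro:approx}
For every $\Lambda\in\cS_{n,q}$ and $\varepsilon>0$, there is a generic sequence of roots $e_1,\dots,e_m$ such that the boundary of $F^0_m(\HH^n)$ is at distance at most $\varepsilon$ from $\Lambda$.
\end{prop}

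\begin{proof}
By Lemma~\ref{le:acausal}, we may assume that $\Lambda$ is acausal. Let it be the graph of $f$, and let $\delta=\min(\varepsilon/4,1)$. Choose distinct points $\omega_1,\dots,\omega_m$ which are $\delta$-dense in $\SS^{n-1}$. The isotropic vectors $u_j=(\omega_j,f(\omega_j))$ satisfy $\sca{u_i}{u_j}<0$ for $i\neq j$.

By Lemma~\ref{le:roots}, we can choose roots $e_j=\lambda_j(\alpha_j,\beta_j)$, with $\lambda_j>0$ and $|\beta_j|=1$, such that $(\alpha_j,\beta_j)$ is as close to $u_j$ as we wish. We make it close enough that
\[
\sca{e_i}{e_j}<0\quad(i\neq j),\qquad\omega_j\cdot\alpha_j>\cos\delta,\qquad d(\beta_j,f(\omega_j))<\delta .
\]
Choosing the $e_j$ one after the other, we can also make the sequence generic. Indeed, the finitely many subspaces $gV_1$, $g\in\cG_{j-1}$, are negative definite, so they avoid a neighborhood of $u_j$.

By Lemma~\ref{le:fold}, the $j$-th fold sends everything into the half-space $\sca{\cdot}{e_j}\leq0$, and the later folds preserve this half-space. So $F^0_m(\HH^n)$ and its boundary lie in all $m$ half-spaces. Let this boundary be the graph of $f^0$. The inequality $\sca{(\omega_j,f^0(\omega_j))}{e_j}\leq0$ reads
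\[
f^0(\omega_j)\cdot\beta_j\geq\omega_j\cdot\alpha_j>\cos\delta .
\]
Hence $d(f^0(\omega_j),f(\omega_j))<2\delta$ for every $j$. Both maps are $1$-Lipschitz, so $d(f^0,f)\leq4\delta\leq\varepsilon$ everywhere.
\end{proof}

\section{Closing up a sequence of folds}\label{sec:closing}

Let $\hat V=V\oplus\RR t$ be the orthogonal sum with $\sca tt=-1$. We regard $\OO(V)$ as the subgroup of $\OO(\hat V)$ fixing $t$. This section is devoted to the following result.

\begin{theo}\label{thm:closing}
Let $e_1,\dots,e_m$ be a generic sequence of roots, and let $R>0$. There are a torsion-free finite index subgroup $\Gamma'\subset\Gamma_Q$, a representation $\rho:\Gamma'\to\Delta_Q$, and a $\rho$-equivariant, piecewise isometric, locally expanding map $F:\HH^n\to\HH^{n,q}$ such that:
\begin{enumerate}
\item $F=F^0_m$ on the open ball $\cB$ of center $o$ and radius $R$;
\item $\rho$ is joined to the inclusion by a path in $\Hom(\Gamma',\OO(\hat V))$.
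\end{enumerate}
\end{theo}

\subsection{Congruence classes of walls}
Write $v=v^0+v^1$ for the decomposition of a vector in $V_0\oplus V_1$, and put
\[
H_v=\{x\in\HH^n:\sca xv=0\}.
\]
Consider the finite set of roots
\[
S=\{g^{-1}e_j:1\leq j\leq m,\ g\in\cG_{j-1}\}.
\]
By genericity, $s^0\neq0$ for $s\in S$. Since $V_0$ has no isotropic vector over $K$, it follows that $\sca{s^0}{s^0}\neq0$. So $H_s$ is a hyperplane if $\sca{s^0}{s^0}>0$, and it is empty otherwise. Enlarging $R$, we assume that each nonempty $H_s$, $s\in S$, meets $\cB$.

Fix an integer $N\geq3$ such that
\[
N>2c\cosh(2R),\qquad\text{where }c=\max_{s\in S}\big|\sca{s^0}{s^0}\big| .
\]
For any root $s$, define its \emph{class}
\[
\cV(s)=\{v\text{ root}:\ v-s\in NL,\ v^1=s^1\}.
\]
If $v\in\cV(s)$, then $\sca{v^0}{v^0}=\sca{s^0}{s^0}$. Thus, for $s\in S$, the set $H_v$ is a hyperplane if $H_s$ is one, and it is empty otherwise.

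\begin{lemma}\label{le:gram}
Let $s,s'\in S$, $v\in\cV(s)$ and $v'\in\cV(s')$. If $H_v$ and $H_{v'}$ meet a common ball of radius $R$, then $\sca v{v'}=\sca s{s'}$. If moreover $s=s'$, then $v=v'$.
\end{lemma}

\begin{proof}
The number $\xi=\sca v{v'}-\sca s{s'}$ belongs to $N\cO$. It is also equal to $\sca{v^0}{v'^0}-\sca{s^0}{s'^0}$. For two hyperplanes of $\HH^n$ at distance at most $2R$, the scalar product of the unit normals has absolute value at most $\cosh(2R)$. This applies to $H_v,H_{v'}$, and also to $H_s,H_{s'}$, which are nonempty and therefore meet $\cB$. Hence $|\xi|\leq2c\cosh(2R)<N$.

At every other embedding $\sigma$, the form is negative definite and the four vectors have square $-1$. So $|\sigma(\xi)|\leq2<N$. All conjugates of the algebraic integer $\xi/N$ thus have absolute value less than $1$, which forces $\xi=0$.

If $s=s'$, we get $\sca v{v'}=-1$. Then $v-v'$ is an isotropic vector of $L\cap V_0$, so it vanishes.
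\end{proof}

The next lemma says that classes are compatible with refraction.

\begin{lemma}\label{le:refract}
Let $s,s_1,\dots,s_k\in S$, let $v\in\cV(s)$, and let $v_i\in\cV(s_i)$. Assume that $H_v,H_{v_1},\dots,H_{v_k}$ contain a common point $x$. Then
\[
v'=r_{v_1}\cdots r_{v_k}v\quad\text{belongs to}\quad\cV(r_{s_1}\cdots r_{s_k}s),
\]
and $x\in H_{v'}$.
\end{lemma}

\begin{proof}
Expanding the reflections gives $v'=v+\sum c_iv_i$. The $c_i\in\cO$ are universal polynomials, with integer coefficients, in the scalar products of $v,v_1,\dots,v_k$. By Lemma~\ref{le:gram}, these scalar products equal those of $s,s_1,\dots,s_k$. So $r_{s_1}\cdots r_{s_k}s=s+\sum c_is_i$ with the same $c_i$. The two vectors are therefore congruent modulo $NL$ and have the same component in $V_1$. Finally $\sca x{v'}=0$, since $x$ is orthogonal to $v$ and to all the $v_i$.
\end{proof}

The nonempty sets $H_v$, for $v\in\cV(s)$ and $s\in S$, will be called \emph{walls}. By Lemma~\ref{le:gram}, a ball of radius $R$ meets at most one wall for each $s\in S$, so the family of walls is locally finite. Let $\cW$ be its union. The components of $\HH^n\setminus\cW$ are the \emph{chambers}. A \emph{chamber at $x$} is a chamber whose closure contains $x$.

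For each $x\in\HH^n$ we fix an open ball $U_x$, centered at $x$, that meets only walls containing $x$. The chambers meeting $U_x$ are exactly the chambers at $x$. In particular, if $y\in U_x$, every chamber at $y$ is a chamber at $x$.

Let $\Gamma_0$ be the group of elements of $\Gamma_Q$ acting trivially on $L/NL$. It has finite index in $\Gamma_Q$, and it is torsion-free because $N\geq3$. It preserves each class $\cV(s)$, so it permutes the chambers.

\subsection{The induction}
For $j=0,\dots,m$ we construct a finite index subgroup $\Gamma_j\subset\Gamma_0$, a representation $\rho_j:\Gamma_j\to\Delta_Q$, and, for each chamber $C$, two elements
\[
D_j(C)\in\Delta_Q,\qquad g_j(C)\in\cG_j .
\]
The first is the isometry that will place $C$ in $\HH^{n,q}$. The second records which piece of the finite model $C$ imitates. We require five properties.

\begin{itemize}
\item[(A)] If $C,C'$ are chambers at $x$, there are $k\geq0$, $s_i\in S$ and $v_i\in\cV(s_i)$, with $x\in H_{v_i}$, such that
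\[
D_j(C')^{-1}D_j(C)=r_{v_1}\cdots r_{v_k},\qquad g_j(C')^{-1}g_j(C)=r_{s_1}\cdots r_{s_k}.
\]
\end{itemize}
Each $r_{v_i}$ fixes $x$. So (A) implies that the formula $F_j(x)=D_j(C)x$, for $x\in\overline C$, defines a continuous, piecewise isometric map $F_j:\HH^n\to\HH^{n,q}$.
\begin{itemize}
\item[(B)] For $\gamma\in\Gamma_j$, we have $D_j(\gamma C)\gamma=\rho_j(\gamma)D_j(C)$ and $g_j(\gamma C)=g_j(C)$. In particular $F_j$ is $\rho_j$-equivariant.
\item[(C)] The map $F_j$ is locally expanding.
\item[(D)] We have $D_j(C)=g_j(C)$ for every chamber $C$ meeting $\cB$, and $F_j=F^0_j$ on $\cB$.
\item[(E)] The representation $\rho_j$ is joined to the inclusion by a path in the space $\Hom(\Gamma_j,\OO(\hat V))$.
\end{itemize}
The case $j=m$ is Theorem~\ref{thm:closing}. For $j=0$, we take $D_0=g_0=1$ and let $\rho_0$ be the inclusion.

Now let $1\leq j\leq m$, and assume that step $j-1$ has been done. In the rest of the section we write $D,g,F,\rho$ for $D_{j-1},g_{j-1},F_{j-1},\rho_{j-1}$. For each chamber $C$, put
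\[
s(C)=g(C)^{-1}e_j\in S .
\]

\subsection{The crease}
Let $Z\subset\cW$ be the set of points $x$ for which there are a chamber $C$ at $x$ and a root $v\in\cV(s(C))$ with $x\in H_v$. For such $x$, $C$, $v$, we put $e(x)=D(C)v$.

\begin{lemma}\label{le:crease}
\begin{enumerate}
\item The root $e(x)$ depends only on $x\in Z$. For every chamber $C'$ at $x$, the root $v'=D(C')^{-1}e(x)$ belongs to $\cV(s(C'))$, and $x\in H_{v'}$.
\item If $x\notin Z$, then $U_x\cap Z=\emptyset$. If $x\in Z$, then
\[
U_x\cap Z=\{y\in U_x:\sca{F(y)}{e(x)}=0\},
\]
and $e(y)=e(x)$ on this set.
\item For $\gamma\in\Gamma_{j-1}$, we have $\gamma Z=Z$ and $e(\gamma x)=\rho(\gamma)e(x)$.
\item We have $\cB\cap Z=\{x\in\cB:\sca{F(x)}{e_j}=0\}$, and $e(x)=e_j$ on this set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C$ and $v$ be as in the definition of $Z$, and let $C'$ be a chamber at $x$. With the notation of (A),
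\[
v':=D(C')^{-1}D(C)v=r_{v_1}\cdots r_{v_k}v,\qquad s(C')=r_{s_1}\cdots r_{s_k}s(C).
\]
By Lemma~\ref{le:refract}, $v'\in\cV(s(C'))$ and $x\in H_{v'}$. By Lemma~\ref{le:gram}, $v'$ is the only element of $\cV(s(C'))$ whose wall contains $x$. Since $D(C')v'=D(C)v$, all choices give the same $e(x)$.

(2) Let $y\in U_x\cap Z$. Choose a chamber $C$ at $y$ and $v\in\cV(s(C))$ with $y\in H_v$. Then $C$ is a chamber at $x$, and the wall $H_v$ contains $x$ because it meets $U_x$. So $x\in Z$ and $e(x)=D(C)v=e(y)$. Moreover $\sca{F(y)}{e(x)}=\sca yv=0$.

Conversely, let $x\in Z$, and let $y\in U_x$ satisfy $\sca{F(y)}{e(x)}=0$. Let $C$ be a chamber at $y$. By (1), the root $v=D(C)^{-1}e(x)$ belongs to $\cV(s(C))$. Since $\sca yv=0$, we get $y\in Z$.

(3) By (B), $s(\gamma C)=s(C)$, and $\gamma$ preserves $\cV(s(C))$. Moreover $D(\gamma C)\gamma v=\rho(\gamma)D(C)v$.

(4) Let $x\in\cB$, and let $C$ be a chamber at $x$. By (D), $D(C)=g(C)$, so $\sca{F(x)}{e_j}=\sca x{s(C)}$. If this number vanishes, we can take $v=s(C)$ in the definition of $Z$. Conversely, suppose that $x\in H_v$ with $v\in\cV(s(C))$. Then $H_{s(C)}$ is nonempty, so it meets $\cB$. Lemma~\ref{le:gram} gives $v=s(C)$. Hence $\sca{F(x)}{e_j}=0$ and $e(x)=g(C)s(C)=e_j$.
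\end{proof}

The set $Z$ may be much smaller than the union of the zero sets of the functions $\sca F{e(x)}$ on $\HH^n$. Only the local description in item (2) is used.

\subsection{Bending along the crease}
For a root $e$ and $\theta\in[0,\pi]$, let $T_\theta(e)\in\OO(\hat V)$ be the rotation of angle $\theta$ in the oriented negative definite plane with basis $(e,t)$, extended by the identity on the orthogonal of that plane. Thus
\[
T_0(e)=1,\qquad T_\pi(e)=r_e\oplus(-1),\qquad hT_\theta(e)h^{-1}=T_\theta(he)\quad(h\in\Delta_Q).
\]

Let $x\in Z$ and let $C$ be a chamber at $x$. By Lemma~\ref{le:crease}(1), the zero set of $y\mapsto\sca{D(C)y}{e(x)}$ is a wall. So the function $\sca F{e(x)}$ has constant nonzero sign on $C$. Put $\epsilon_x(C)=1$ if this sign is positive, and $\epsilon_x(C)=0$ otherwise. For any $x\in\HH^n$ and any chamber $C$ at $x$, define
\[
\tau_x(C)=\begin{cases}T_\theta(e(x))^{\epsilon_x(C)}&\text{if }x\in Z,\\1&\text{if }x\notin Z.\end{cases}
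\]
We call a map $A$ from the set of chambers to $\OO(\hat V)$ a \emph{$\theta$-bending} if, for every $x$, the element $A(C)\tau_x(C)^{-1}$ is the same for all chambers $C$ at $x$.

In the same way, if $C$ meets $\cB$, the function $\sca{F(y)}{e_j}=\sca y{s(C)}$ has constant nonzero sign on $C$. Put $\epsilon(C)=1$ if it is positive, and $\epsilon(C)=0$ otherwise.

\begin{lemma}\label{le:bending}
There is a unique $\theta$-bending $A_\theta$ such that $A_\theta(C)=T_\theta(e_j)^{\epsilon(C)}$ for all chambers $C$ meeting $\cB$. Every $\theta$-bending is obtained from $A_\theta$ by left multiplication by a constant. For each $C$, the element $A_\theta(C)$ is a finite product of elements $T_\theta(e)^{\pm1}$, where the roots $e$ and the exponents do not depend on $\theta$.
\end{lemma}

\begin{proof}
Let $y\in U_x$. We claim that $\tau_x(C)\tau_y(C)^{-1}$ is the same for all chambers $C$ at $y$. We use Lemma~\ref{le:crease}(2). If $y\in Z$, then $x\in Z$ and $e(x)=e(y)$, so $\tau_x(C)=\tau_y(C)$. If $y\notin Z$, then $\tau_y=1$. In that case either $x\notin Z$ and $\tau_x=1$, or $\sca{F(y)}{e(x)}\neq0$ and $\epsilon_x$ is constant on the chambers at $y$. This proves the claim.

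Regard $\tau_x$ as a function on $U_x\setminus\cW$. To each open set $W\subset\HH^n$, associate the set of functions $W\setminus\cW\to\OO(\hat V)$ which agree, near each $x\in W$, with a left multiple of $\tau_x$ by a constant. This defines a sheaf. By the claim, its sections over $U_x$ are exactly the left multiples of $\tau_x$. So the sheaf is locally constant, and $\OO(\hat V)$ acts simply transitively on each stalk. Since $\HH^n$ is simply connected, every section over a connected open set extends uniquely to a global section.

Global sections are locally constant off $\cW$, so they are precisely the $\theta$-bendings. By Lemma~\ref{le:crease}(4), the map $C\mapsto T_\theta(e_j)^{\epsilon(C)}$ is a section over $\cB$. This proves the first two assertions.

For the last one, note that $A_\theta(C')=A_\theta(C)\tau_x(C)^{-1}\tau_x(C')$ when $C$ and $C'$ are chambers at $x$. Any chamber is joined to a chamber meeting $\cB$ by a finite sequence of such steps.
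\end{proof}

Let $\gamma\in\Gamma_{j-1}$. By Lemma~\ref{le:crease}(3) and the equivariance of $F$, we have $\tau_{\gamma x}(\gamma C)=\rho(\gamma)\tau_x(C)\rho(\gamma)^{-1}$. So $C\mapsto\rho(\gamma)^{-1}A_\theta(\gamma C)\rho(\gamma)$ is again a $\theta$-bending. By Lemma~\ref{le:bending}, there is a unique $\rho^\theta(\gamma)\in\OO(\hat V)$ such that
\begin{equation}\label{eq:equiv}
A_\theta(\gamma C)\,\rho(\gamma)=\rho^\theta(\gamma)\,A_\theta(C)\qquad\text{for all chambers }C .
\end{equation}
Uniqueness shows that $\rho^\theta$ is a representation of $\Gamma_{j-1}$. By the last assertion of the lemma, it depends continuously on $\theta$, and it equals $\rho$ for $\theta=0$.

\subsection{End of the proof of Theorem~\ref{thm:closing}}
Take $\theta=\pi$. By Lemma~\ref{le:bending}, we can write
\[
A_\pi(C)=P(C)\oplus(-1)^{\kappa(C)},\qquad P(C)\in\Delta_Q,\quad\kappa(C)\in\{0,1\}.
\]
Then \eqref{eq:equiv} shows that $\rho^\pi=\rho'\oplus\chi$, where $\rho':\Gamma_{j-1}\to\Delta_Q$ and $\chi:\Gamma_{j-1}\to\{\pm1\}$ are homomorphisms. We define
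\[
\Gamma_j=\ker\chi,\qquad\rho_j=\rho'|_{\Gamma_j},\qquad D_j(C)=P(C)D(C),\qquad g_j(C)=r_{e_j}^{\kappa(C)}g(C).
\]
The subgroup $\Gamma_j$ has index at most two in $\Gamma_{j-1}$, and $g_j(C)\in\cG_j$. We check the five properties.

(A) Let $C,C'$ be chambers at $x$. If $x\notin Z$, or if $\epsilon_x(C)=\epsilon_x(C')$, then $A_\pi(C)=A_\pi(C')$. The two quotients in (A) are then the same as at step $j-1$. Otherwise $P(C')^{-1}P(C)=r_{e(x)}$ and $\kappa(C)\neq\kappa(C')$. Put $v=D(C)^{-1}e(x)$. Then
\begin{align*}
D_j(C')^{-1}D_j(C)&=D(C')^{-1}r_{e(x)}D(C)=\big(D(C')^{-1}D(C)\big)\,r_v,\\
g_j(C')^{-1}g_j(C)&=g(C')^{-1}r_{e_j}\,g(C)=\big(g(C')^{-1}g(C)\big)\,r_{s(C)} .
\end{align*}
By Lemma~\ref{le:crease}(1), $v\in\cV(s(C))$ and $x\in H_v$. So (A) follows from step $j-1$.

(B) For $\gamma\in\Gamma_j$, equation \eqref{eq:equiv} gives $P(\gamma C)\rho(\gamma)=\rho_j(\gamma)P(C)$ and $\kappa(\gamma C)=\kappa(C)$. Therefore
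\[
D_j(\gamma C)\gamma=P(\gamma C)\rho(\gamma)D(C)=\rho_j(\gamma)D_j(C),\qquad g_j(\gamma C)=g_j(C).
\]

(C) Let $x\in\HH^n$. Since $A_\pi$ is a $\pi$-bending, there is $b\in\Delta_Q$ such that, on $U_x$, we have $F_j=b\circ\Phi_{e(x)}\circ F$ if $x\in Z$, and $F_j=b\circ F$ if $x\notin Z$. We conclude by Lemma~\ref{le:fold}(1).

(D) If $C$ meets $\cB$, then $P(C)=r_{e_j}^{\epsilon(C)}$ and $\kappa(C)=\epsilon(C)$. So $D_j(C)=g_j(C)$, and $F_j=\Phi_{e_j}\circ F=F_j^0$ on $\cB$.

(E) The restrictions of the $\rho^\theta$ to $\Gamma_j$ form a path from $\rho_{j-1}|_{\Gamma_j}$ to $\rho_j$. We concatenate it with the restriction of the path obtained at step $j-1$.

This completes the induction and proves Theorem~\ref{thm:closing}.\qed

\section{Density of limit sets}\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}
Theorem~\ref{thm:main} is the case $q=1$ of Theorem~\ref{thm:general}. As explained in Section~\ref{sub:arith}, we may assume that $\Gamma$ is commensurable with $\Gamma_Q$ for some form $Q$. We take $\Delta=\Delta_Q$.

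Let $\Lambda\in\cS_{n,q}$ and $\varepsilon>0$. Proposition~\ref{pro:approx} gives a generic sequence of roots such that the spacelike graph $X^0=F^0_m(\HH^n)$ has its boundary within $\varepsilon/2$ of $\Lambda$. Put $o'=\pi(F^0_m(o))$. The hyperbolic balls $\cB'$ of center $o'$ and radius $R$ exhaust $\DD^n$ as $R\to\infty$. Choose $R$ so large that every point of $\SS^{n-1}$ is within spherical distance $\varepsilon/4$ of $\cB'$.

Let $\Gamma'$, $\rho$ and $F$ be given by Theorem~\ref{thm:closing} for this $R$. Replacing $\Gamma'$ by $\Gamma'\cap\Gamma$, we can assume that $\Gamma'\subset\Gamma$. Item (2) of Theorem~\ref{thm:general} holds by construction. The path provided by Theorem~\ref{thm:closing} starts in $\Hom(\Gamma',\SO_0(\hat V))$, so it stays there. This gives item (3). It also shows that $\rho$ takes its values in $\OO(V)\cap\SO_0(\hat V)=\SO_0(V)$.

By Proposition~\ref{pro:graph}, $F$ is an equivariant homeomorphism from $\HH^n$ onto a spacelike graph $X$. So $\Gamma'$ acts freely, properly discontinuously and cocompactly on $X$ through $\rho$. In particular $\rho$ is faithful and discrete. By Theorem~\ref{thm:BBK} and Remark~\ref{rk:limitset}, $\rho$ is quasi-Fuchsian and $\HH^{n,q}$-convex cocompact, with limit set $\partial X$.

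It remains to locate $\partial X$. The inverse of $\pi\circ F$ is $1$-Lipschitz and sends $o'$ to $o$, so it sends $\cB'$ into $\cB$. Since $F=F_m^0$ on $\cB$, the graphs $X$ and $X^0$ coincide over $\cB'$. Both are graphs of $1$-Lipschitz maps for the spherical distances. Hence $\partial X$ is within $\varepsilon/2$ of $\partial X^0$, and within $\varepsilon$ of $\Lambda$. This is item (1).\qed

\subsection{Proof of Corollary~\ref{cor:limits}}
(1) Recall from \cite[\S3]{Bar} that
\[
E(\Lambda)=\{z\in\AdS_{n+1}:\sca zu<0\text{ for all }u\in\Lambda\}.
\]
Let $Y\subset E(\Lambda)$ be compact, and let $Y'$ be a compact neighborhood of $Y$ in $E(\Lambda)$. By compactness, $Y'\subset E(\Lambda')$ for every $\Lambda'$ close enough to $\Lambda$. By Theorem~\ref{thm:main}, we can take for $\Lambda'$ the limit set of a quasi-Fuchsian representation $\rho$ of a finite index subgroup $\Gamma'\subset\Gamma$. The action of $\rho(\Gamma')$ on $E(\Lambda')$ is free and properly discontinuous, and the quotient is GHC \cite[\S4]{Bar}.

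Only finitely many nontrivial $\gamma\in\Gamma'$ satisfy $\rho(\gamma)Y'\cap Y'\neq\emptyset$. Since $\Gamma'$ is residually finite, some finite index subgroup contains none of them. Then $Y'$ embeds in the corresponding finite cover, which is still GHC.

(2) By \cite[Theorem A]{SST}, taking the asymptotic boundary is a homeomorphism between two spaces. The first is the space of complete maximal $n$-submanifolds, with the topology of smooth convergence on compact sets. The second is the space of spheres called non-negative in \cite{SST}, which are the images in $\PP(V)$ of the elements of $\cS_{n,q}$.

Approximate the boundary of the given submanifold by limit sets of representations $\rho_k$ as in Theorem~\ref{thm:general}. The maximal submanifolds bounded by these limit sets converge to the given one. They are preserved by the $\rho_k$, and the actions are proper and cocompact \cite[\S1.4]{SST}.\qed

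\subsection{Proof of Theorem~\ref{thm:ubiquity}}
We first justify the statement in parentheses. If $n+q$ is even, $\SO_0(q+1,n)$ is a simple group of type $B$ and of real rank at least two. Its lattices are arithmetic by Margulis' theorem, and all arithmetic groups of type $B$ are defined by quadratic forms (see \cite{WM}).

Now let $\Delta$ be as in the theorem. Its quadratic form is defined over a totally real field $K$, and its nontrivial conjugates are definite. The form is anisotropic over $K$, because $\Delta$ is uniform. We diagonalize it, scale it so that the last coefficient is $-1$, and clear the denominators of the other coefficients by squares. This gives a form $Q$ as in Section~\ref{sub:arith}. The space $\cS_{n,q}$ is invariant under $\OO(V)$, so after a conjugation we may assume that $\Delta$ is commensurable with $\Delta_Q$.

Let $\Gamma$ be a torsion-free finite index subgroup of $\Gamma_Q$, and let $M=\Gamma\backslash\HH^n$. The proof of Theorem~\ref{thm:general} produces representations $\rho:\Gamma'\to\Delta_Q$ whose limit sets approximate $\Lambda$. The subgroup $\rho^{-1}(\Delta)$ has finite index in $\Gamma'$. Its image is an Anosov subgroup of $\Delta$ with the same limit set as $\rho$.

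Finally, assume that $q=1$ and that $\Lambda$ spans $\RR^{2,n}$. Then all nearby spheres also span $\RR^{2,n}$, so the approximating subgroups preserve no totally geodesic copy of $\HH^n$. Glorieux and Monclair proved that such quasi-Fuchsian groups are Zariski dense \cite{GM}.\qed

\begin{thebibliography}{MST}

\bibitem[BL]{BL} S.~Ballas and D.~D.~Long, \emph{Constructing thin subgroups of $\mathrm{SL}(n+1,\RR)$ via bending}, arXiv:1809.02689.

\bibitem[Bar]{Bar} T.~Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. \textbf{101} (2015), 1--46.

\bibitem[BM]{BM} T.~Barbot and Q.~M\'erigot, \emph{Anosov AdS representations are quasi-Fuchsian}, Groups Geom. Dyn. \textbf{6} (2012), 441--483.

\bibitem[BK]{BK} J.~Beyrer and F.~Kassel, \emph{$\HH^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. \textbf{35} (2025), 1223--1312; section numbers refer to arXiv:2305.15031.

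\bibitem[Bre]{Bre} U.~Brehm, \emph{Extensions of distance reducing mappings to piecewise congruent mappings on $\RR^m$}, J. Geom. \textbf{16} (1981), 187--193.

\bibitem[CF]{CF} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.

\bibitem[DGK]{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata \textbf{192} (2018), 87--126.

\bibitem[GM]{GM} O.~Glorieux and D.~Monclair, \emph{Regularity of limit sets of AdS quasi-Fuchsian groups}, arXiv:1809.10639.

\bibitem[HJ]{HJ} X.~H.~Han and R.~Jiang, \emph{Asymptotically geodesic hypersurfaces and the fundamental groups of hyperbolic manifolds}, arXiv:2603.24869.

\bibitem[JM]{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 48--106.

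\bibitem[KLM]{KLM} J.~Kahn, F.~Labourie and S.~Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, arXiv:1805.10189.

\bibitem[KM]{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem[LM]{LM} G.-S.~Lee and L.~Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. \textbf{372} (2019), 153--186.

\bibitem[Mes]{Mes} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata \textbf{126} (2007), 3--45.

\bibitem[Mil]{Mil} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem[MST]{MST} D.~Monclair, J.-M.~Schlenker and N.~Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

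\bibitem[Mos]{Mos} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies \textbf{78}, Princeton University Press, 1973.

\bibitem[SST]{SST} A.~Seppi, G.~Smith and J.~Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, arXiv:2305.15103.

\bibitem[Wie]{Wie} A.~Wienhard, \emph{An invitation to higher Teichm\"uller theory}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, Vol.~II.

\bibitem[WM]{WM} D.~Witte Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\end{thebibliography}

\end{document}
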